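\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bk}{\Bbbk}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\CY}{\mathrm{CY}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
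\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\wt}{wt}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title[Calabi--Yau surface pairs without seminormalization]
{Moduli of boundary polarized Calabi--Yau surface pairs without seminormalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the whole moduli stack of boundary polarized Calabi--Yau surface pairs $(X,D)$, with its natural and possibly non-reduced structure, has an asymptotically good moduli space whose connected components are projective. Earlier constructions applied to the seminormalized closure of a bounded family. The result is effective. If $N(K_X+D)\sim 0$, then allowing points of Gorenstein index greater than $N$ can add connected components to the moduli space but does not change the existing ones, and the bound $N$ is optimal. For plane curves of every degree we show further that the moduli space is normal. It is therefore the common ample model of the Hodge line bundle on the K-moduli space and on Hacking's moduli space, as conjectured by Ascher, DeVleming, and Liu.
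\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Compact moduli spaces of pairs $(X,D)$ are provided by KSBA theory when $K_X+D$ is ample, and by K-stability when it is anti-ample. Between these two cases lie the \emph{boundary polarized CY pairs} of \cite{ABB}, the projective slc pairs with $K_X+D\sim_\bQ0$ and $D$ ample. Their moduli stack satisfies the valuative criteria for the existence of a proper good moduli space. However, it is not quasi-compact, since the Gorenstein index of $X$ is unbounded already among degenerations of plane cubics.

For surfaces, the known remedy is to bound the index by an integer $m$, construct a good moduli space, and let $m$ grow. This was done for plane curves in \cite[Thm.~1.3]{ABB}, and for the closure of any bounded family by Blum and Liu \cite[Thm.~1.1]{BL}. Both papers analyze the S-equivalence classes to show that the transition maps are eventually bijective. They then replace the stack by its seminormalization in order to turn these bijections into isomorphisms. This leaves open whether the stack itself has a moduli space, and how large $m$ must be. We answer both questions.

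\subsection{Moduli of surface pairs}
Let $\cM=\cM(\chi,N,c)$ be the stack of all boundary polarized CY surface pairs $(X,D)$ with anticanonical Hilbert function $\chi$, marked coefficient $c$, and $N(K_X+D)\sim0$; see Section~\ref{ss:stack}. Let $\cM_m\subset\cM$ be the open substack on which $K_X$ has index at most $m$ at each point.

\begin{thm}\label{t:main}
There is an asymptotically good moduli space $\phi:\cM\to M$ with the following properties.
\begin{enumerate}
\item The map $\phi$ is universal among maps to algebraic spaces, and $M(\bk)$ is the set of S-equivalence classes of pairs in $\cM(\bk)$.
\item The space $M$ is a disjoint union of projective schemes, and the Hodge line bundle is ample on each of them.
\item For every $m\geq N$, the good moduli space $M_m$ of $\cM_m$ is an open and closed subscheme of~$M$.
\end{enumerate}
\end{thm}

No smoothability, boundedness or reducedness is assumed. The space $M$ can have infinitely many connected components (Example~\ref{e:infinite}), so the disjoint union in (2) is necessary. For the closure of a bounded family we obtain the following.

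\begin{cor}\label{c:closure}
Let $S\to\cM_n$ be a morphism from a scheme of finite type, and let $\cZ$ be its scheme theoretic image in $\cM$. Then $\cZ$ has a projective asymptotically good moduli space. It is the good moduli space of $\cZ\cap\cM_m$ for every $m\geq\max\{n,N\}$.
\end{cor}

For instance, if $X$ is a degeneration of smooth del Pezzo surfaces, then $(X,D)$ is S-equivalent to a pair whose points have index at most $N$. The bound $N$ is optimal for every $N\geq2$ (Example~\ref{e:sharp}).

\subsection{Moduli of plane curve pairs}
Let $\cP_d^{\CY}$ be the closure of the stack of pairs $(\bP^2,\frac3dC)$ with $C$ smooth of degree $d\geq3$. Here $N=d/3$ if $3\mid d$, and $N=d$ otherwise. Put $\cP^{\CY}_{d,m}=\cP_d^{\CY}\cap\cM_m$. As in \cite{ABB}, we write $P_d^{\rm K}$ and $P_d^{\rm H}$ for the K-moduli space and Hacking's moduli space on the two sides of the Calabi--Yau wall.

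\begin{thm}\label{t:plane}
For every $d\geq3$, the stack $\cP_d^{\CY}$ has an asymptotically good moduli space $P_d^{\CY}$, and the following hold.
\begin{enumerate}
\item $P_d^{\CY}$ is the good moduli space of $\cP_{d,m}^{\CY}$ for every $m\geq N$.
\item $P_d^{\CY}$ is a normal projective variety.
\item $P_d^{\CY}$ is the ample model of the Hodge line bundle on $P_d^{\rm K}$ and, if $d\geq4$, on $P_d^{\rm H}$.
\end{enumerate}
\end{thm}

The main case is $3\mid d$, since for $3\nmid d$ the stack is smooth and of finite type \cite{ABB}. When $3\mid d$, a moduli space was previously constructed only for the seminormalization of the stack, and it was shown to be normal for $d=3,6$ \cite[\S16.1]{ABB}. Statement (3) is the description of the Calabi--Yau moduli space conjectured in \cite[Conj.~1.8]{ADL}.

\subsection{Sketch of proof}
We compare $M_{a-1}$ and $M_a$ by deformation theory, without classifying S-equivalence classes. A point $p\in X$ of index $a>N$ either persists in every deformation, or persists exactly along the zero locus of one function $t_p$. In the second case a weighted blowup of $p$ defines a test configuration. The main geometric step is to show that this test configuration stays in $\cM_a$. It follows that a closed point of $\cM_a$ carries a $\bG_m$-action attached to $p$. A local cohomology computation shows that $t_p$ is the only generator of the deformation ring that can have negative weight, and that no minimal relation has negative weight. Hence inverting $t_p$ does not change the ring of invariants.

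For Theorem~\ref{t:plane} we reduce normality to a statement about certain weight spaces in the deformation ring of a degenerate cubic pair. At the Type III point, we index the homogeneous functions by divisor classes on a rational surface. The functions we need correspond to nef classes. We factor them into local deformation parameters, using a Markov triple that depends on the class.

\subsection{Relation to other work}
The filtration by index comes from \cite{ABB}. We use the result of \cite{BL} that the Hodge line bundle is ample on the seminormal moduli spaces. Lemma~\ref{l:local} refines their analysis of index one covers in \cite[Thm.~3.5]{BL}. Chu \cite{Chu} recently constructed and described a good moduli space for the index one locus in the case of cubic surfaces with their lines, again after seminormalization. Bakker, Filipazzi, Mauri, and Tsimerman \cite{BFMT} proved the b-semiampleness conjecture and constructed normal compactifications on which the Hodge line bundle is ample, in all dimensions. Their construction is Hodge theoretic and does not identify these spaces with moduli spaces of the stacks considered here.

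Our weight argument is in the spirit of Teleman's quantization theorem \cite{Tel}. The dictionary between functions and divisor classes in Section~\ref{ss:III} is suggested by the mirror construction of Gross, Hacking, and Keel \cite{GHK}, although we do not use that construction. The decomposition of divisor classes used there is due to Engel and Friedman \cite{EF}.

We do not treat pairs $(X,\Delta+D)$ with an additional log Fano boundary $\Delta$; the seminormal result of \cite{BL} allows $\Delta$ with standard coefficients. In dimension at least three, the analogue of Theorem~\ref{t:main} fails by examples announced in \cite[\S1.4]{ABB}.

\subsection{Structure of the paper}
Section~\ref{s:prelim} collects the results we quote. In Section~\ref{s:index} we construct the $\bG_m$-action attached to a point of large index, and in Section~\ref{s:stab} we compare $M_{a-1}$ with $M_a$. Section~\ref{s:normal} treats normality for plane curves. The main theorems are proved in Section~\ref{s:proofs}, and Section~\ref{s:examples} contains two examples.

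\section{Preliminaries}\label{s:prelim}

\subsection{Conventions}
We work over an algebraically closed field $\bk$ of characteristic $0$ and use the terminology of \cite{ABB}. All test configurations are weakly special. The \emph{index} of $p\in X$ is the least $a>0$ such that $aK_X$ is Cartier at $p$. The notation $\{f=0\}\subset\frac1a(w_1,w_2,w_3)$ means the quotient of the hypersurface $\{f=0\}\subset\bA^3_{x,y,z}$ by $\mu_a$ acting with weights $w_1,w_2,w_3$.

\subsection{The moduli stack}\label{ss:stack}
Fix $N\in\bZ_{>0}$, $c\in\frac1N\bZ_{>0}$, and a function $\chi$. An object of $\cM=\cM(\chi,N,c)$ over a Noetherian scheme $S$ is a flat projective morphism $X\to S$ with a K-flat relative Mumford divisor $B$, such that for $D=cB$:
\begin{itemize}
\item the fibers $(X_s,D_s)$ are boundary polarized CY surface pairs with $\chi(\omega_{X_s}^{[-i]})=\chi(i)$ for $i\in\bN$;
\item $\omega_{X/S}^{[N]}(ND)$ is the pullback of a line bundle on $S$, the $N$-th power of the Hodge line bundle;
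\item the sheaves $\omega_{X/S}^{[i]}(jB)$, for $i,j\in\bZ$, are flat and commute with base change.
\end{itemize}
This is the stack of \cite[Def.~3.6]{ABB} with $\Delta=0$. A morphism from a stack to an algebraic space is an \emph{asymptotically good moduli space} if the stack is an increasing union of open substacks, on each of which the morphism is a good moduli space \cite[Def.~13.1]{ABB}.

\begin{thm}\label{t:known}
The following hold.
\begin{enumerate}
\item $\cM$ is algebraic and locally of finite type with affine diagonal. It is S-complete and $\Theta$-reductive with respect to DVRs essentially of finite type over $\bk$ \cite[Thm.~1.1]{ABB}.
\item The groups $\Aut^0(X,D)$ are tori. Every specialization of $\bk$-points of $\cM$ comes from a test configuration, and two points are S-equivalent if and only if their closures meet \cite[Thm.~6.5, Lem.~6.10 and its proof]{ABB}.
\item Each $\cM_m$ is of finite type \cite[Prop.~3.3]{BL}.
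\item The seminormalization of the closure of a bounded family in $\cM$ has a projective asymptotically good moduli space. It parametrizes S-equivalence classes, and the Hodge line bundle is ample on it \cite[Thm.~1.1]{BL}.
\end{enumerate}
\end{thm}

\subsection{Local charts}\label{ss:charts}
Let $\cU\subset\cM$ be a locally closed substack of finite type with a good moduli space $\phi:\cU\to U$. Let $x\in\cU$ be a closed point, with stabilizer $G$ and torus $\bT=G^0$. Let $\hA$ be the $G$-equivariant miniversal deformation ring of $\cU$ at $x$, and let $A=\bigoplus_\gamma A_\gamma$ be the sum of its $\bT$-weight spaces. By \cite[Thms.~4.12 and 4.16]{AHR},
\[
\widehat\cO_{U,\phi(x)}=A^G\qquad\text{and}\qquad \cU\times_U\Spec A^G\cong[\Spec A/G].
\]
We call $A$ the \emph{chart} of $\cU$ at $x$. Each $A_\gamma$ is finite over $A^G$. Every nonempty closed $\bT$-invariant subset of $\Spec A$ contains the origin. Such a subset is therefore determined by its preimage in $\Spec\hA$.

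\subsection{Deformations}\label{ss:def}
For $(X,cB)\in\cM(\bk)$, consider the covering stack
\[
\fX=\Big[\Spec_X\bigoplus_{i,j\in\bZ}\omega_X^{[i]}(jB)\Big/\bG_m^2\Big].
\]
Locally it is the quotient of a finite cover, \'etale in codimension one, by the dual of the group of local divisor classes generated by $K_X$ and $B$. Thus $\fX$ is a Gorenstein Deligne--Mumford stack on which $B$ is Cartier. Put $T^i(\fX)=\Ext^i(\bL_\fX,\cO_\fX)$.

Passing between coarse spaces and covering stacks identifies the deformations of $(X,cB)$ in $\cM$ with the deformations of $\fX$ together with the Cartier divisor $B$. See \cite[\S3]{Hac} and the proof of \cite[Prop.~11.4]{ABB}, which applies with $\bG_m^2$ in place of $\bG_m$. The sheaves $\cO_X$ and $\cO_X(B)$ have no higher cohomology \cite[Thm.~1.7]{Fuj}, so forgetting $B$ is a smooth map of deformation functors. Consequently:
\begin{itemize}
\item the tangent space of $\cM$ is an extension of $T^1(\fX)$ by a quotient of $H^0(X,\cO_X(B))$;
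\item the space of minimal relations of the deformation ring is a quotient of $T^2(\fX)^\vee$.
\end{itemize}
Both statements are equivariant for $\Aut(X,D)$.

\section{Points of large index}\label{s:index}

In this section, we attach a one-parameter subgroup to a point of the following kind.

\begin{defn}\label{d:T}
A point $p\in X$ of index $a\geq2$ is a \emph{T-point} if it is formally isomorphic to
\[
0\in\{xy=\epsilon z^{aw}\}\subset\tfrac1a(b,a-b,1),
\]
where $0<b<a$, $\gcd(a,b)=1$, $w\geq1$, and $\epsilon\in\{0,1\}$. We put $f_0=xy-z^a$ if $\epsilon=w=1$, and $f_0=xy$ otherwise.
\end{defn}

\begin{prop}\label{p:action}
Let $a>N$, let $(X,D)$ be a closed point of $\cM_a$, and let $p\in X$ be a T-point of index $a$. Then there are a one-parameter subgroup $\xi_p$ of $\Aut(X,D)$ and an invariant open neighborhood $W$ of $p$ with the following properties.
\begin{enumerate}
\item $W\cong\{f_0=0\}\subset\frac1a(b,a-b,1)$, and the coordinates have $\xi_p$-weights $-\frac1a(b,a-b,1)$.
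\item For sufficiently divisible $j>0$, the weights of $H^0(X,-jK_X)$ lie in $[0,j/a]$. The common zero locus of the sections of positive weight is $Z:=X\setminus W$.
\item $\xi_p$ acts trivially near every other T-point of index $a$.
\end{enumerate}
\end{prop}

\subsection{The index in families}

\begin{lem}\label{l:local}
Consider a family in $\cM$ over the spectrum $S$ of a complete local ring with algebraically closed residue field. Let $p$ be a point of index $a>N$ on the closed fiber $(X,D)$.
\begin{enumerate}
\item If $p$ is not a T-point, then every fiber has a point of index $a$.
\item If $p$ is a T-point, there is a function $t_p$ on $S$ such that a fiber has a point of index $a$ specializing to $p$ if and only if it lies over $\{t_p=0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
At $p$, the divisor $N(K_X+D)$ is Cartier and $NK_X$ is not. So $p$ lies on the $\bQ$-Cartier divisor $D$ and is not an lc center of $X$. By \cite[Thm.~4.21]{KSB}, the index one cover of $p\in X$ is smooth, Du Val, normal crossing, or a pinch point. Write it as $\{f=0\}\subset\widehat\bA^3_{x,y,z}$, with $\mu_a$ acting diagonally and $f$ semi-invariant. In the smooth case take $f=z$ with $z$ invariant. The action is free on $\{f=0\}\setminus0$, and it is faithful on the generator $\operatorname{Res}(dx\wedge dy\wedge dz/f)$ of the canonical sheaf.

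Since the sheaves $\omega^{[i]}$ commute with base change, the cover deforms equivariantly to $\{\mathbf f=0\}\subset\widehat\bA^3_S$. The index of a point of a fiber is the order of its stabilizer. If $f$ is not invariant, then $\mathbf f(0)=0$, and the origin gives a point of index $a$ in every fiber. If a coordinate, say $z$, is invariant, then $f(0,0,z)\neq0$ by freeness. So $\{\mathbf f(0,0,z)=0\}$ is finite and flat over $S$, and again every fiber has a point of index $a$.

Suppose now that $f$ is invariant and no coordinate is. Then $f$ has multiplicity two and the determinant character is faithful. If the quadratic part of $f$ has rank one, then some coordinate has a character of order two, so $\mu_a$ contains an involution. It has determinant $-1$. It is not a reflection, since a fixed plane would meet $\{f=0\}$ in a curve. Hence it is $-\mathrm{id}$, and $f$ has no cubic terms. This is impossible for a Du Val point of type $D$ or $E$, and for a pinch point.

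So the rank is at least two. The only self-dual character that can occur is the sign character, so the equivariant Morse lemma gives $f=xy-g(z)$. The character of $z$ is then the determinant, which is faithful. The character of $x$ is faithful because the $x$-axis lies on the surface. Thus $p$ is a T-point, which proves (1).

At a T-point, $\mu_a$ acts freely on $\bA^3\setminus0$. Hence (2) holds with $t_p=\mathbf f(0)$.
\end{proof}

\begin{cor}[{cf.\ \cite[Thm.~3.6]{BL}}]\label{c:gms}
For $m\geq N$, the stack $\cM_m$ has a separated good moduli space $M_m$.
\end{cor}

\begin{proof}
By Lemma~\ref{l:local}, a family over a regular two-dimensional base cannot leave $\cM_m$ at an isolated point. So $\cM_m$ inherits S-completeness and $\Theta$-reductivity from $\cM$. Now apply Theorem~\ref{t:known}(3) and \cite[Thm.~A]{AHLH}.
\end{proof}

\subsection{A weighted blowup}
Let $(X,D)\in\cM_a(\bk)$ with $a>N$, and let $p$ be a T-point of index $a$. Let $\pi:Y\to X$ be the weighted blowup of $p$ with weights $\frac1a(b,a-b,1)$. Its exceptional curve is $E=\{f_0=0\}\subset\bP(b,a-b,1)$. Near $E$, the surface $Y$ has the three charts
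\[
\tfrac1b(-a,1)_{e,z},\qquad \tfrac1{a-b}(-a,1)_{e,z},\qquad \{xy=\epsilon e^{w-1}\}\subset\bA^3,
\]
and $E=\{e=0\}$ in each. If $E$ is reducible, its node is an lc center of $(Y,E)$. Elsewhere along $E$, the surface $Y$ is smooth except possibly at two cyclic quotient singularities, of orders $b$ and $a-b$.

We have $K_Y+E=\pi^*K_X+\frac1aE$. The log discrepancy of a component of $E$ with respect to $(X,D)$ therefore lies in $[0,\frac1a]\cap\frac1N\bZ=\{0\}$. If $D_Y$ is the strict transform of $D$, this gives
\begin{equation}\label{e:crepant}
\pi^*D=D_Y+\tfrac1aE\qquad\text{and}\qquad K_Y+E+D_Y=\pi^*(K_X+D).
\end{equation}

\begin{lem}\label{l:nef}
The divisor $H=-(K_Y+E)$ is nef.
\end{lem}

\begin{proof}
Replace $Y$ by its normalization, with conductor $\Gamma$, so that $H=-(K_Y+\Gamma+E)\sim_\bQ D_Y$. The divisor $H$ is ample on $E$. Suppose that $H\cdot C<0$ for an irreducible curve $C$. Since $H+\frac1aE=-\pi^*K_X$ is positive on $C$, the curve $C$ meets $E$ and
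\begin{equation}\label{e:mu}
0<\mu:=\frac{-H\cdot C}{E\cdot C}<\frac1a.
\end{equation}
Moreover $C$ is a component of $D_Y$ with $C^2<0$. In particular it avoids the points lying over the node of $E$. Define $c_0>0$ by $(K_Y+\Gamma+E+c_0C)\cdot C=0$. Then $c_0C^2=D_Y\cdot C$, so $c_0$ is at most the coefficient of $C$ in $D_Y$. Thus $(Y,\Gamma+E+c_0C)$ is lc. We use the classification of lc surface germs with nonzero reduced boundary \cite[Thm.~4.15]{KM}: they are toric or dihedral.

\medskip\noindent\emph{Case 1: $(Y,\Gamma+E+C)$ is lc along $C$.}
As $(K_Y+\Gamma+E+C)\cdot C\leq0$, the different on the normalization of $C$ has degree at most $2$. It has coefficient $1$ at each point of $E\cup\Gamma$. It has coefficient at least $\frac12$ at each singular point of $Y$, with equality only at an $A_1$ point. At a point of $C\cap E$, the two curves are the axes of a cyclic quotient singularity of some order $r\in\{1,b,a-b\}$, and their local intersection number is $1/r$.

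If $C$ meets $E$ at two points, of orders $r_1$ and $r_2$, then $Y$ is smooth along the rest of $C$. So $H\cdot C\in\frac1{r_1r_2}\bZ$, and $\mu\geq1/(r_1+r_2)\geq1/a$. If $C$ meets $E$ at one point, of order $r$, then $H$ fails to be Cartier at no more than one point of $C\setminus E$. Hence $jH$ is Cartier along $C\setminus E$ for some $j\leq a$. So $H\cdot C\in\frac1{rj}\bZ$, and $\mu\geq1/j\geq1/a$. Both conclusions contradict \eqref{e:mu}.

\medskip\noindent\emph{Case 2: $(Y,\Gamma+E+C)$ is not lc along $C$.}
Then $c_0<1$. Contracting $C$ gives an lc germ $(Y',\Gamma'+E')$ over which $C$ has log discrepancy $1-c_0\in(0,1)$. If the germ were toric, the log discrepancy of $C$ with respect to the full toric boundary would be an integer less than $1$, hence $0$. This would put us in Case 1. So the germ is dihedral, and $E'$ is its only boundary branch.

On the minimal resolution of $Y'$ there is a chain of curves of coefficient $1$, running from $E'$ to a curve $\Lambda$. Two $(-2)$-curves of coefficient $\frac12$ meet $\Lambda$. A divisor of log discrepancy less than $1$ is monomial on this model. Hence $c_0=\frac12$, and $C$ has weights $(n,1)$ along $\Lambda$ and one of the two $(-2)$-curves, for some $n\geq0$.

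Let $Y''\to Y$ extract only $\Lambda$. On $Y''$, the curve $C$ meets $\Lambda$ transversally at a smooth point and has $C^2=-2/(2n+1)$. If $n>0$, it also passes through a point off $E\cup\Gamma\cup\Lambda$ with resolution graph $[2,\dots,2,3]$ of length $n$. This point has type $\frac1{2n+1}(1,-2)$ and index $2n+1$. Therefore $2n+1\leq a$.

The curve $\Lambda\subset Y''$ passes through an $A_1$ point and meets $E$ at a point of some order $r$. So $\Lambda\cdot E=1/r$ and $\ell:=-\Lambda^2\in\frac12+\frac1r\bZ$. On $Y$ we obtain
\[
H\cdot C=\frac12C^2=-\frac1{2n+1}+\frac1{2\ell},\qquad E\cdot C=\frac1{r\ell},\qquad
\mu=\frac{r(\ell-\frac12-n)}{2n+1}.
\]
The last numerator is an integer, so $\mu\geq1/(2n+1)\geq1/a$. This contradicts \eqref{e:mu}.
\end{proof}

\subsection{The test configuration}

\begin{proof}[Proof of Proposition~\ref{p:action}]
Let $\Pi:\cY\to X\times\bA^1_u$ be the weighted blowup of $(p,0)$ with the weights above and with weight $1$ on $u$. Its central fiber is the reduced divisor $Y+P$, where
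\[
P=\{f_0=0\}\subset\bP(b,a-b,1,a)\qquad\text{and}\qquad Y\cap P=E.
\]
We have $K_\cY=\Pi^*K_{X\times\bA^1}+\frac1aP$. Let $\cD_\cY$ be the strict transform of $D\times\bA^1$. By \eqref{e:crepant}, the pair $(\cY,\cD_\cY+\cY_0)$ is crepant to $(X\times\bA^1,D\times\bA^1+X\times0)$. In particular it is slc.

The divisor $-K_\cY$ restricts to $H$ on $Y$ and to $\cO_P(1)$ on $P$. It is nef over $\bA^1$ by Lemma~\ref{l:nef}. For $\delta$ slightly less than $1/a$, the pair $(\cY,\delta Y)$ is slc and
\[
-(K_\cY+\delta Y)\sim_\bQ-\Pi^*K_{X\times\bA^1}-(\tfrac1a-\delta)P
\]
is ample over $\bA^1$. So $-K_\cY$ is semiample over $\bA^1$ by the base point free theorem for slc pairs \cite[Thm.~1.15]{Fuj}. Let $\rho:\cY\to\cX$ be the anticanonical model. The homogeneous coordinate ring of $\cX_0$ embeds in the section ring of $\cY_0$. Hence $\cX_0$ is reduced and $\cX$ is demi-normal. As $\rho$ is crepant, $(\cX,\rho_*\cD_\cY)$ is a test configuration of $(X,D)$. It is a family in $\cM$ by \cite[Lems.~2.7, 2.11 and 3.3]{ABB}.

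Every curve contracted by $\rho$ lies in $Y$ and meets $E$, and $\rho$ has connected fibers. So $\rho$ is an isomorphism over $\cX\setminus\rho(E)$. The complement $\cX_0\setminus\rho(E)$ is the disjoint union of $W:=P\setminus E$ and an open subset of $X$ on which $\bG_m$ acts trivially. All its points have index at most $a$.

We claim that every T-point of $\cX_0$ lying on $\rho(E)$ has index less than $a$. At a T-point, the index equals the Cartier index of the pullback of $K_{\cX_0}$ to any branch of the normalization. The components of $P$ are components of the normalization of $\cX_0$. On them $K_{\cX_0}$ pulls back to $\cO_P(-1)$, whose index at a point of $E$ divides $b$ or $a-b$. This proves the claim.

By Lemma~\ref{l:local}(1), a point of $\cX_0$ of index greater than $a$ would be a T-point. The claim excludes this, so the test configuration lies in $\cM_a$. Since $(X,D)$ is closed in $\cM_a$, the map $\bA^1\to\cM_a$ factors through $B\Aut(X,D)$, and the family is trivial. This identifies $X$ with $\cX_0$. The closure of $\{p\}\times\bG_m$ is a section consisting of non-Gorenstein points. It is therefore constant, and $p$ corresponds to the vertex of $W$.

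Let $\xi_p$ be the induced action, normalized so that $u$ has weight $1$. Statement (1) holds by construction, and (3) follows from the claim. For (2), use the embedding
\[
H^0(\cX_0,-jK_{\cX_0})\subset H^0(Y,jH)\oplus H^0(P,\cO_P(j)).
\]
The first summand has weight $0$. In the second, the weight of a monomial is its exponent in $u$, which lies in $[0,j/a]$. Sections of positive weight thus vanish on $Z=\rho(Y)$. They have no common zero on $W\setminus p$, which has no fixed points. They have none at $p$, where $-jK_X$ has weight $j/a$.
\end{proof}

\section{Stabilization of good moduli spaces}\label{s:stab}

The goal of this section is the following theorem.

\begin{thm}\label{t:stab}
For every $a>N$, the natural map $M_{a-1}\to M_a$ is an open and closed immersion.
\end{thm}

We first compute the weights of $\xi_p$ on deformations and obstructions.

\begin{prop}\label{p:weights}
In the setting of Proposition~\ref{p:action}, the following hold for the action of $\xi_p$.
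\begin{enumerate}
\item $T^2(\fX)$ and $H^0(X,\cO_X(B))$ have no positive weights.
\item The part of $T^1(\fX)$ of positive weight has dimension at most one, and the differential of $t_p$ is injective on it.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\fW\subset\fX$ be the preimage of $W$.

\medskip\noindent\emph{Step 1: The restriction $T^i(\fX)\to T^i(\fW)$ is an isomorphism in positive weights.}
We must show that $\RHom(\bL_\fX,R\underline\Gamma_Z\cO_\fX)$ has no positive weights. By Proposition~\ref{p:action}(2), $Z$ is covered by affine open sets $U=\{h\neq0\}$, where $h$ is an invariant section of some $-jK_X$. The ring $\cO(U)$ has nonnegative weights, its positive part cuts out $Z\cap U$, and $\omega_U^{[j]}$ has an invariant generator. An intersection of such sets has the same form. So by a \v Cech argument it suffices to work over one small $U$.

Write $\fX|_U=[\Spec R/J]$ with $J$ finite. A finite cover of $\xi_p$ acts on $R$. As $R$ is reduced and integral over $\cO(U)$, it has nonnegative weights. The module $\omega_R$ is free on a generator of weight $0$. Present $R$ as a quotient of a polynomial ring $Q$ on variables of nonnegative weight, and let $Q_+$ be the ideal generated by those of positive weight. Then
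\[
R\Gamma_{Q_+}(R)\cong R\Gamma_{Q_+}(\omega_R)\cong\RHom_Q\big(R,R\Gamma_{Q_+}(\omega_Q)\big)[\dim Q-2]
\]
as graded complexes. The complex $R\Gamma_{Q_+}(\omega_Q)$ has no positive weights, since each variable $x$ of positive weight contributes a factor $x^{-i}\,dx/x$ with $i\geq0$. The $Q$-module $R$ has a free resolution generated in nonnegative weights. Hence $R\Gamma_{Q_+}(R)$ has no positive weights. Finally, $\bL_R$ is represented by a bounded above complex of finite free $R$-modules generated in nonnegative weights. So $\RHom_R(\bL_R,R\Gamma_{Q_+}(R))$ has no positive weights either.

\medskip\noindent\emph{Step 2: Computation on $\fW$.}
The divisor $B$ is invariant. If $W$ has a double curve, that curve is the union of $p$ and one orbit, so $B$ meets it only at $p$. Hence $B$ is Cartier on $W\setminus p$. Thus $\fW=[\widetilde W/J]$, where $\widetilde W$ is a connected $S_2$ cover of $\{f_0=0\}\subset\bA^3$ that is \'etale away from the origin. The punctured surface $\{xy=0\}\setminus0$ is simply connected. So either $\widetilde W=\{x'y'=0\}$, in which case we put $a'=a$, or $\widetilde W=\{x'y'=z^{a'}\}$ with $a'\mid a$.

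In both cases $\widetilde W$ is a hypersurface, so $T^2(\fW)=0$. The space $T^1(\widetilde W)$ is spanned by the deformations that add $z^i$ to the equation, and these have weight $(a'-i)/a$. The weights of $T^1(\fW)$ are integers. A positive weight therefore occurs only for $a'=a$ and $i=0$. This is the direction measured by $t_p$.

\medskip\noindent\emph{Step 3: The divisor.}
Let $g\in H^0(X,\cO_X(B))$ be a nonzero weight vector, viewed as a rational function. Let $\sigma\in H^0(X,-jK_X)$ cut out $jD=jcB$. Then $g^{jc}\sigma$ is a nonzero section of $-jK_X$, and $\sigma$ has nonnegative weight. By Proposition~\ref{p:action}(2), the weight of $g$ is at most $\frac1{ca}\leq\frac Na<1$. Being an integer, it is at most $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stab}]
Let $(X,D)$ be a closed point of $\cM_a$, with chart $A$ and groups $\bT\subset G$. We show that $M_{a-1}\times_{M_a}\Spec A^G$ is either empty or equal to $\Spec A^G$. The theorem then follows by flat descent, since both spaces are of finite type.

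Let $p_1,\dots,p_r$ be the points of $X$ of index $a$. If one of them is not a T-point, the fiber product is empty by Lemma~\ref{l:local}(1). Assume that all of them are T-points, and put $\xi_i=\xi_{p_i}$. Choosing the local equations $\bT$-equivariantly gives homogeneous elements $t_i=t_{p_i}\in A$. Put $t=t_1\cdots t_r$. By Lemma~\ref{l:local}(2), the preimage of $\cM_{a-1}$ in $\Spec A$ is $\{t\neq0\}$. Good moduli spaces commute with base change, so
\[
M_{a-1}\times_{M_a}\Spec A^G=\Spec A[1/t]^G.
\]

By Proposition~\ref{p:action}(1) and (3), the $\xi_i$-weight of $t_j$ is $-1$ if $i=j$, and $0$ otherwise. If the tangent space has no positive $\xi_i$-weight for some $i$, then $A$ has no negative $\xi_i$-weight. In that case $t_i=0$ and the fiber product is empty. Otherwise, Proposition~\ref{p:weights} and Section~\ref{ss:def} give a $\bT$-homogeneous presentation
\[
\hA=\bk[[t_1,\dots,t_r,z_1,\dots,z_n]]/(g_1,\dots,g_l),
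\]
in which every $z_j$ and every $g_j$ has nonnegative weight for every $\xi_i$.

Let $\gamma$ be the $\bT$-weight of $t$. We claim that $t^e:A_0\to A_{e\gamma}$ is bijective for all $e\geq0$. A monomial whose $\xi_i$-weight is at most $-e$ for every $i$ is divisible by $t^e$. This proves surjectivity. For injectivity, suppose that $t^eh=\sum h_jg_j$ in the power series ring, with $h$ of weight $0$. We may take each $h_j$ to be homogeneous, with $h_jg_j$ of weight $e\gamma$. Then $h_j$ has $\xi_i$-weight at most $-e$ for every $i$, so it is divisible by $t^e$. Cancelling $t^e$ shows that $h\in(g_1,\dots,g_l)$.

The claim gives $A[1/t]^\bT=A^\bT$. Taking $G/\bT$-invariants finishes the proof.
\end{proof}

\section{Normality for plane curves}\label{s:normal}

In this section $d=3N$. The stack $\cP^{\CY}_{d,N}$ is closed in $\cM_N$, so it has a separated good moduli space $P^{\CY}_{d,N}$. We prove normality at the points not covered by \cite[Prop.~12.6]{ABB}.

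\begin{thm}\label{t:normal}
Let $E\subset\bP^2$ be a smooth cubic or the triangle $\{xyz=0\}$. Then $P^{\CY}_{d,N}$ is normal at the image of $(\bP^2,\frac1N(NE))$.
\end{thm}

\subsection{Reduction to cubics}
The good moduli space of $\cP^{\CY}_{3,N}$ is the $j$-line $\bP^1$. Indeed, the boundary curves form a flat family of nodal curves of arithmetic genus one \cite[Prop.~11.10]{ABB}. So we have morphisms $P_3^{\rm K}\to P^{\CY}_{3,N}\to\bP^1$ whose composition is an isomorphism. The first is then a closed immersion with dense image in a reduced space, hence an isomorphism.

Let $(X,E)$ be a closed point of $\cP^{\CY}_{3,N}$, with chart $A$ and groups $\bT\subset G$. The ring $A$ is reduced; let $\tA$ be its normalization. Smooth plane cubics are dense in $\Spec A$ and are determined by $j$. Hence $G$ permutes the irreducible components of $\Spec A$ transitively, and the field of $G$-invariant rational functions is $\Frac(A^G)$. In particular $\tA^G=A^G$.

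\begin{lem}\label{l:reduction}
Let $V=H^0(X,\cO_X(NE))/\bk$. Suppose that $A_\gamma=\tA_\gamma$ whenever $\gamma$ is a nonempty sum of weights of $V$. Then $P^{\CY}_{d,N}$ is normal at the image of $(X,\frac1N(NE))$.
\end{lem}

\begin{proof}
By the hypothesis and the equality $\tA^G=A^G$, the ring
\[
(A\otimes\Sym V^\vee)^G=\bigoplus_{i\geq0}\Hom_G(\Sym^iV,A)
\]
equals $(\tA\otimes\Sym V^\vee)^G$. It is therefore normal. So is its completion $\hA[[V^\vee]]^G$ at the origin.

Consider the stack of triples $(X',E',B')$ such that $(X',E')\in\cM(\chi,1,1)$ and $(X',\frac1NB')\in\cM(\chi,N,\frac1N)$. By \cite[Prop.~3.5]{ABB}, it is open in a projective bundle over each of these two stacks. Let $\cW$ be the closure of the locus where $X'\cong\bP^2$. It is the preimage of $\cP_3^{\CY}$ and also of $\cP_d^{\CY}$, so it is smooth and representable over both. At $(X,E,NE)$ both projections preserve the stabilizer $G$.

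By the first projection, the deformation ring of $\cW$ at this point is $\hA[[V^\vee]]$. By the second, it is $G$-equivariantly a power series ring over the deformation ring $\hA_d$ of $\cP_d^{\CY}$. So $\hA_d^G$ is a retract of the normal domain $\hA[[V^\vee]]^G$, and is itself normal. Test configurations do not depend on the marking, so $(X,\frac1N(NE))$ is closed in $\cP^{\CY}_{d,N}$. Thus $\hA_d^G$ is the completed local ring in question.
\end{proof}

\subsection{Elliptic cones}
Let $E\subset\bP^2$ be a smooth cubic. The degeneration to the normal cone takes $(\bP^2,E)$ to $(X,E)$, where $X$ is the projective cone over $(E,\cO_E(3))$. The two lc places of $(X,E)$ induce the grading action and its inverse. Hence all its test configurations are products by \cite[Lem.~4.7]{ABB}, and it is a closed point. Deformations of such cones were studied by Pinkham \cite{Pin}; we prove directly what we need.

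\begin{prop}\label{p:elliptic}
The chart $A$ at $(X,E)$ satisfies $A_\gamma=\tA_\gamma$ for all $\gamma\neq0$.
\end{prop}

\begin{proof}
Here $\bT=\bG_m$ and $G/\bT=E[9]\rtimes\Aut(E,0)$, and $G$ contains the theta group of $\cO_E(3)$. The group $G'=\Aut(\bP^2,E)=E[3]\rtimes\Aut(E,0)$ has index $9$ in $G/\bT$.

Apply the degeneration to the normal cone to the miniversal family of plane cubics over $R=\bk[[\sigma]]$. This gives a $\bT\times G'$-equivariant map $A\to R[u]$, where we normalize the grading so that $u$ has weight $1$. The direction $\partial_\sigma$ deforms the curve $E$. In the direction $\partial_u$, the extension class of the normal sequence of $E$ is $u$ times the class of
\[
0\to T_E\to T_{\bP^2}|_E\to N_{E/\bP^2}\to0.
\]
This class is nonzero because $T_{\bP^2}$ is ample and $T_E$ is trivial. Hence $A\to R[u]$ is surjective.

The $G$-translates of $\Spec R[u]$ contain all smooth plane cubics in $\Spec A$, so they are its irreducible components. Thus $\tA=\prod_{i=1}^nR[u]$ with $n\leq9$. Choose an element of $A_0$ that restricts to a uniformizer of $R$ on every component. Modulo this element, $\tA_1$ becomes an $n$-dimensional representation of $G$, in which $A_1$ has nonzero image. A nonzero representation of the theta group of central weight $\pm1$ has dimension at least $9$ \cite[\S1]{Mum}. So the image is everything, and $A_1=\tA_1$ by Nakayama's lemma. For $i\geq1$, the space $\tA_i$ is spanned by products of elements of $\tA_1$, and the result follows.
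\end{proof}

\subsection{The Type III point}\label{ss:III}

\subsubsection{The closed point}
Let $e_1=(2,-1)$, $e_2=(-1,2)$, $e_3=(-1,-1)$ be the vertices of the anticanonical polygon of $\bP^2$. Let $\deg:\bR^2\to\bR$ be the convex piecewise linear function for which this polygon is $\{\deg\leq1\}$. Let $\Sigma_m$ be the complete fan whose rays are spanned by the primitive vectors $v$ with $\deg v\leq m$. We write $v\in\Sigma_m$ for these vectors. There are nine of degree one. Between two consecutive ones the rays form a Farey sequence, so $\Sigma_m$ is smooth. Put $\Sigma=\Sigma_N$ and
\begin{equation}\label{e:X}
X=\Proj\bk[s,\,x_v:v\in\Sigma]/(x_vx_w:v\neq w\text{ not adjacent}),\qquad E=\{s=0\},
\end{equation}
where $s$ has degree $1$ and $x_v$ has degree $\deg v$. A strictly convex function on $\Sigma$ defines a toric test configuration from $(\bP^2,\{xyz=0\})$ to $(X,E)$.

For each $v\in\Sigma$, the curve $E$ has a node $p_v$, at which only $x_v$ is nonzero. Let $v',v''$ be the neighbors of $v$, and let $a,a',a''$ be the three degrees. Then $p_v\in X$ is $\{xy=0\}\subset\frac1a(a',a'',1)$, which has index $a$. All other points are Gorenstein.

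The pair $(X,E)$ is closed in $\cP^{\CY}_{3,N}$. Indeed, by \cite[Lem.~4.7]{ABB} a test configuration is given on each component by a concave piecewise linear function on the corresponding cone. These functions agree along the rays. A break along a new ray $v$ produces a point of index at least $\deg v>N$. If there is no break, the test configuration is a product.

The torus $\bT$ scales the variables $x_v$ independently. We write $\bZ^\Sigma$ for its character lattice, with basis $(\delta_v)$. The group $G/\bT$ is the symmetry group of the cyclic sequence of degrees, which is dihedral of order $18$. The weights of the space $V$ in Lemma~\ref{l:reduction} lie in $\bN^\Sigma\setminus0$. So we need the following.

\begin{prop}\label{p:III}
The chart $A$ at $(X,E)$ satisfies $A_\gamma=\tA_\gamma$ for all $\gamma\in\bN^\Sigma\setminus0$.
\end{prop}

\subsubsection{An auxiliary rational surface}
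Blow up the toric surface with fan $\Sigma_m$ at a general point of each of the three boundary divisors indexed by $e_1,e_2,e_3$. Call the result $Y_m$, and let $\Delta=\sum\Delta_v$ be the strict transform of the boundary. It is an anticanonical cycle. A $(-1)$-curve not contained in $\Delta$ is called \emph{interior}. The divisor $F=\sum(\deg v)\Delta_v$ satisfies $F\cdot\Delta_v=0$ for all $v$. The \emph{degree} of an interior $(-1)$-curve $C$ meeting $\Delta_v$ is $F\cdot C=\deg v$.

Put $Y=Y_N$ and define
\[
\wt:\Pic Y\to\bZ^\Sigma,\qquad \wt(\beta)=\sum_v(\beta\cdot\Delta_v)\,\delta_v.
\]
For $\gamma\in\bZ^\Sigma$, let $h(\gamma)$ be the class of $\sum\gamma_vv$ in $\bZ^2/\langle e_1,e_2,e_3\rangle\cong\bZ/3$, and put $\deg\gamma=\sum\gamma_v\deg v$. The classes pulled back from the toric surface map onto $\{\sum\gamma_vv=0\}$, and the exceptional curves map to the $\delta_{e_i}$. So the image of $\wt$ is $L=\ker h$, and its kernel is $\bZ F$. On the nine vectors of degree one, $h$ takes the values $0,1,2,0,\dots$ in cyclic order. Hence the $G$-translates of $L$ are the three distinct lattices
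\begin{equation}\label{e:lattices}
\{\gamma:h(\gamma)\equiv i\deg\gamma \bmod 3\},\qquad i\in\bZ/3.
\end{equation}

A \emph{toric model} of $Y_m$ is a triple $\tau=\{C_1,C_2,C_3\}$ of disjoint interior $(-1)$-curves whose contraction gives a toric pair. Let $\tau_0$ be the model used to define $Y_m$. Given $\tau$, suppose that $C_i$ meets $\Delta_{v_i}$ and has degree $a_i$. The fan of the contracted surface is identified with $\Sigma_m$ cone by cone, which gives $\bR^2$ a new linear structure. Since $F\cdot\Delta_v=0$, the function $\deg$ is convex for this structure, and each $C_i$ contributes a break of size $a_i$ along $v_i$. There are no other breaks. So the $v_i$ are distinct, $\sum a_iv_i=0$, and $\{\deg\leq1\}$ is a triangle with vertices $v_i/a_i$.

Let $(X_\tau,E_\tau)$ be the toric pair with this anticanonical polygon. It has $K^2=9$. At the $i$-th vertex, the two linear pieces of $\deg$ differ by $a_i$ times a primitive covector vanishing on $v_i$. The corresponding fixed point is therefore a Wahl singularity of index $a_i$, or a smooth point if $a_i=1$. By \cite[Thm.~4.1]{HP},
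\[
X_\tau\cong\bP(a_1^2,a_2^2,a_3^2)\qquad\text{with}\qquad a_1^2+a_2^2+a_3^2=3a_1a_2a_3.
\]
In particular $3\nmid a_i$. The pair $(X_\tau,E_\tau)$ is a smooth point of $\cP_3^{\CY}$ \cite[Ex.~9.4, Prop.~11.5]{ABB}.

\begin{lem}\label{l:models}
Every set of disjoint interior $(-1)$-curves on $Y$ is contained in a toric model of $Y$. Every toric model of $Y$ is joined to $\tau_0$ by a chain of toric models of $Y$ in which consecutive members share a curve.
\end{lem}

\begin{proof}
Let $\tau$ be a toric model of $Y_m$. After enlarging $m$, we may assume that $-v_3$, taken in the linear structure of $\tau$, is a ray. The rays $\pm v_3$ define a ruling. The fiber containing $C_3$ is $C_3+C_3'$, and $\{C_1,C_2,C_3'\}$ is again a toric model. The curve $C_3'$ has degree $\deg(-v_3)=(a_1^2+a_2^2)/a_3$. This is the usual mutation of Markov triples, and it lowers the largest entry unless the triple is $(1,1,1)$.

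Now contract a given set of disjoint interior $(-1)$-curves on $Y$, and apply \cite[Prop.~1.3]{GHK}: after blowing up nodes of the boundary, any Looijenga pair contracts to a toric pair along interior curves. As $\Delta^\perp=\bZ F$, there are no $(-2)$-curves outside $\Delta$. So the given set extends to a toric model of some $Y_m$. Mutate the largest entry for as long as it exceeds $N$. The given curves have degree at most $N$, so they are never replaced. Once all three degrees are at most $N$, the model descends to $Y$. This proves the first statement.

Continuing to mutate, we reach the degrees $(1,1,1)$. Then $\wt(C_i)=\delta_{v_i}\in L$ forces $v_i\in\{e_1,e_2,e_3\}$. So $C_i$ differs from a curve of $\tau_0$ by a multiple of $F$, and $C_i^2=-1$ forces this multiple to be zero.
\end{proof}

The second half of the next proof is the decomposition of Engel and Friedman \cite{EF}, in our special case.

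\begin{lem}\label{l:decomp}
Let $\beta\in\Pic Y$ satisfy $\wt(\beta)\in\bN^\Sigma\setminus0$, and $\beta\cdot C\geq0$ for all interior $(-1)$-curves $C$. Then there is a toric model $\{C_1,C_2,C_3\}$ of $Y$ such that
\[
\beta=\sum_v\alpha_v\Delta_v+\sum_{i=1}^3b_i(\Delta_{v_i}+C_i),
\]
with $\alpha_v,b_i\in\bN$ and some $b_i>0$.
\end{lem}

\begin{proof}
We first show that $\beta$ is nef. An extremal ray of $\overline{NE}(Y)$ that is $K_Y$-negative is spanned by a $(-1)$-curve. One that is $\Delta_v$-negative is spanned by $\Delta_v$. Any other is orthogonal to every $\Delta_v$, so it is spanned by $F$. The class $\beta$ is nonnegative on all of these.

Next, every nonzero nef class $\beta'$ has an effective representative containing a boundary component. If $\beta'\cdot\Delta=0$, then $\beta'$ is a multiple of $F$. Otherwise Riemann--Roch gives $h^0(\beta')\geq1+\frac12\beta'\cdot\Delta$. Some $v$ has $\beta'\cdot\Delta_v\leq\frac19\beta'\cdot\Delta$, and for this $v$ we get $h^0(\beta'-\Delta_v)>0$.

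Choose an effective representative of $\beta$ whose boundary part has maximal degree with respect to an ample divisor. By the previous paragraph, the remaining part contains no nonzero nef effective divisor. Its components are therefore negative curves, hence interior $(-1)$-curves. They are disjoint, since two $(-1)$-curves that meet have nef sum. By Lemma~\ref{l:models}, we can write $\beta=\sum\alpha'_v\Delta_v+\sum b_iC_i$ for a toric model. Since $\alpha'_{v_i}-b_i=\beta\cdot C_i\geq0$, this can be regrouped as claimed. Some $b_i$ is positive because $\beta\cdot F>0$.
\end{proof}

\subsubsection{The deformation ring}

\begin{proof}[Proof of Proposition~\ref{p:III}]
We have $A^G=\bk[[q]]$, where $q=1/j$.

\medskip\noindent\emph{Step 1: Local parameters.}
By the equivariant Morse lemma, the index one cover of the miniversal family at $p_v$ can be written as
\[
xy=t_v+u_vz^a+\cdots,\qquad E=\{z=0\},\qquad a=\deg v,
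\]
with $t_v,u_v\in A$ homogeneous. The function $z^a$ has weight $-\delta_v$. The function $xy$ has weight $\delta_{v'}+\delta_{v''}-\frac{a'+a''}a\delta_v$, which equals $\wt(\Delta_v)$ because $F\cdot\Delta_v=0$. So $t_v$ has weight $\wt(\Delta_v)$, and $u_v$ has weight $\wt(\Delta_v)+\delta_v$. The node $p_v$ of $E$ deforms as $x^ay^a=t_v^a$. It therefore persists exactly over $\{t_v=0\}\subset\Spec A$, and $q=\prod t_v^{\deg v}$ up to a unit.

Let $\tau$ be a toric model of $Y$. A toric test configuration takes $(X_\tau,E_\tau)$ to $(X,E)$, and the three nodes of $E_\tau$ specialize to the points $p_{v_i}$. It gives a regular point $y_\tau\in\Spec A$. At this point $t_v\neq0$ for $v\neq v_1,v_2,v_3$. Also $t_{v_i}=0$ and $u_{v_i}\neq0$, since the index one cover of the $i$-th fixed point is $xy=z^{a_i}$.

The nodes of $E_\tau$ can be smoothed independently, because $H^2(T_{X_\tau}(-\log E_\tau))=H^2(\cO_{X_\tau}^{\oplus2})=0$. So there is a prime divisor through $y_\tau$ on which $t_{v_i}$ vanishes and the other two $t_{v_j}$ do not. Let $\nu_{\tau,i}$ be its valuation, scaled so that $\nu_{\tau,i}(t_{v_i})=1$. Then
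\begin{equation}\label{e:nu}
\nu_{\tau,i}(t_v)=\Delta_v\cdot C_i\qquad\text{and}\qquad\nu_{\tau,i}(u_{v_j})=0=(\Delta_{v_j}+C_j)\cdot C_i.
\end{equation}

\medskip\noindent\emph{Step 2: Irreducible components.}
The \emph{weight lattice} of a component of $\Spec A$ is the group generated by the weights of its coordinate ring. The functions $t_v$ and $u_{v_i}$ are nonzero on the component through $y_\tau$, and the classes $\Delta_v$ and $C_i$ generate $\Pic Y$. So the weight lattice of that component contains $L$.

Let $\Spec A'$ be the component through $y_{\tau_0}$. The torus $\Aut^0(\bP^2,\{xyz=0\})\subset\bT$ has a subgroup of order $3$ that acts trivially on the base of the miniversal deformation $xyz+t_1x^3+t_2y^3+t_3z^3$. This subgroup acts trivially on the tangent space at $y_{\tau_0}$, hence on $A'$. As $L$ has index $3$, the weight lattice of $A'$ is exactly $L$.

The stabilizer of $y_{\tau_0}$ has image of order $6$ in $G/\bT$, so $\Spec A$ has at most three components. It follows that it has exactly three, and that their weight lattices are the lattices \eqref{e:lattices}. In particular every $y_\tau$ lies on $\Spec A'$. The weight of $u_{v_i}$ lies in $L$ and has degree $a_i\not\equiv0\bmod 3$. So it lies in neither of the other two lattices, and $u_{v_i}$ vanishes on the other two components.

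\medskip\noindent\emph{Step 3: Homogeneous functions and divisor classes.}
The field $\Frac(A')^\bT$ is a finite extension of $\bk((q))$. Since $q$ vanishes to order one along the nodal cubics, it equals $\bk((q))$. Let $\Phi$ be the group of nonzero homogeneous elements of $\Frac(A')$, modulo $\bk[[q]]^\times$. It is an extension of $L$ by $q^\bZ$. For each $\tau$, it is generated by the $t_v$ and the three $u_{v_i}$.

An element of $\Phi$ is determined by its weight and its value under $\nu_{\tau,1}$. Likewise an element of $\Pic Y$ is determined by its weight and its intersection with $C_1$. So by \eqref{e:nu} there is a weight preserving isomorphism
\[
\iota_\tau:\Phi\to\Pic Y,\qquad t_v\mapsto\Delta_v,\qquad u_{v_i}\mapsto\Delta_{v_i}+C_i,
\]
and $\nu_{\tau,i}(g)=\iota_\tau(g)\cdot C_i$ for all $g$ and $i$. The $\Delta_v$ and any one $C_i$ span $\Pic(Y)_\bQ$. Hence two toric models that share a curve give the same isomorphism. By Lemma~\ref{l:models}, the map $\iota=\iota_\tau$ is independent of $\tau$.

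\medskip\noindent\emph{Step 4: Conclusion.}
Let $g$ be a nonzero element of weight $\gamma\in\bN^\Sigma\setminus0$ in the normalization of $A'$. All the valuations $\nu_{\tau,i}$ are nonnegative on $g$, and every interior $(-1)$-curve belongs to a toric model. So Lemma~\ref{l:decomp} applies to $\iota(g)$. It shows that $g$ is the restriction of an element
\[
\varepsilon\cdot\prod_vt_v^{\alpha_v}\prod_iu_{v_i}^{b_i}\in A,\qquad\varepsilon\in\bk[[q]]^\times,
\]
with some $b_i>0$. By Step 2, this element vanishes on the other two components. Thus $(g,0,0)\in\tA$ lies in $A$. Since $G$ permutes the components transitively and preserves $\bN^\Sigma\setminus0$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:normal}]
Combine Lemma~\ref{l:reduction} with Propositions~\ref{p:elliptic} and~\ref{p:III}. For an elliptic cone, note that the weights of $V$ are nonzero and all have the same sign.
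\end{proof}

\section{Proofs of main theorems}\label{s:proofs}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Corollary~\ref{c:gms} and Theorem~\ref{t:stab}, the spaces $M_m$ for $m\geq N$ form a chain of open and closed immersions. Let $M$ be their union. The maps $\cM_m\to M_m$ glue to a map $\phi:\cM\to M$. The open substacks
\[
\cU_m=\cM_m\sqcup\bigsqcup_{a>m}\big(\cM_a\setminus\phi^{-1}(M_{a-1})\big),\qquad m\geq N,
\]
increase and exhaust $\cM$, and each $\cU_m\to M$ is a good moduli space. So $\phi$ is an asymptotically good moduli space. Statement (1) follows from \cite[Prop.~13.3]{ABB} and Theorem~\ref{t:known}(2).

It remains to show that each $M_m$ is projective with ample Hodge line bundle. A power of this bundle descends to $M_m$ by \cite[Prop.~14.9]{ABB}. Let $M'$ be the projective scheme that Theorem~\ref{t:known}(4) attaches to the closure of $\cM_m$. Since $M_m$ is closed in $M$, the universal property gives a morphism $M'\to M_m$. It is bijective by (1), and it is proper because $M_m$ is separated. So it is finite and surjective, and it is compatible with the Hodge line bundles. Properness and ampleness therefore descend to $M_m$.
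\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:closure}]
Let $m\geq\max\{n,N\}$. The closed substack $\cZ\cap\cM_m$ is the scheme theoretic image of $S$ in $\cM_m$. Its good moduli space is its scheme theoretic image in $M_m$ \cite[Lem.~4.14]{Alp}. By Theorem~\ref{t:main}(3), this is the scheme theoretic image of $S\to M$. It is projective and does not depend on $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:plane}]
Existence, projectivity, and (1) are the case $n=1$ of Corollary~\ref{c:closure}. By \cite[Prop.~12.6]{ABB}, the space $P_d^{\CY}$ is integral, and it is normal except possibly where the source is a point or an elliptic curve. By \cite[Thms.~10.1 and 10.2]{ABB}, such pairs occur only if $3\mid d$, and they are S-equivalent to the pairs of Theorem~\ref{t:normal}. This proves (2).

The universal property of good moduli spaces gives morphisms to $P_d^{\CY}$ from $P_d^{\rm K}$ and, for $d\geq4$, from $P_d^{\rm H}$. Each is a proper birational morphism $\psi$ of varieties by \cite[Thm.~1.3]{ABB}. By (2), we have $\psi_*\cO=\cO$. So $\psi$ identifies the section rings of the Hodge line bundles. This bundle is ample on $P_d^{\CY}$, which proves (3).
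\end{proof}

\section{Examples}\label{s:examples}

\begin{example}[The bound $N$ is optimal]\label{e:sharp}
Let $N\geq2$ and $X=\bP(1,N-1,N^2)$, with coordinates $x,y,z$. The point $[0:0:1]$ is a Wahl singularity of index $N$, and all other points have smaller index. Let $B\in|-NK_X|$ be general. If $N=2$, this system is base point free. In general it contains $x^{N^3+N^2}$, $z^{N+1}$, and $x^2y^{N^2+2N+2}$. So its only possible base point is $[0:1:0]$, where $B$ has multiplicity at most $2$ on the smooth cover. Hence $(X,\frac1NB)$ is klt, and it is S-equivalent only to itself \cite[Prop.~6.11]{ABB}.

By \cite[Prop.~3.1]{HP}, the Wahl singularity can be smoothed in a $\bQ$-Gorenstein deformation of $X$, and $B$ deforms with $X$. So the pair lies in the closure of $\cM_{N-1}$, but it is not S-equivalent to a pair in $\cM_{N-1}$. Thus $N$ cannot be replaced by $N-1$ in Theorem~\ref{t:main}(3) or in Corollary~\ref{c:closure}.
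\end{example}

\begin{example}[Infinitely many components]\label{e:infinite}
Formula \eqref{e:X} makes sense for any cyclic sequence of at least four positive degrees in which consecutive entries are coprime. It gives a boundary polarized CY pair with $K_X+E\sim0$. The Hilbert function depends only on the multiset of unordered pairs of consecutive entries.

For $a\geq3$, the sequence of degrees of $\Sigma_a$ contains the pattern $(1,a,a-1)$ nine times. Reverse the arc between the middle entries of two consecutive occurrences. The resulting pair has the Hilbert function $\chi$ of $\bP^2$, and it lies in $\cM_a\subset\cM(\chi,1,1)$. It contains the point $\{xy=0\}\subset\frac1a(1,1,1)$, whose equation is not $\mu_a$-invariant. Such a point cannot specialize to a T-point of index $a$. So the closed point of $\cM_a$ in the closure of this pair has a point of index $a$ that is not a T-point. By the proof of Theorem~\ref{t:stab}, its image is not in $M_{a-1}$. Hence $M_{a-1}\neq M_a$ for all $a\geq3$, and $M$ has infinitely many connected components.
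\end{example}

\end{document}
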